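\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf d}
\newcommand{\haus}{\mathscr H}
\newcommand{\di}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Rigidity of the waist inequality on the sphere and\\ sharp stability in arbitrary codimension}
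\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the waist inequality, every continuous map from $\Sp^n$ to $\R^k$ has a fibre at least as large as an equator of codimension $k$. We prove the sharp quantitative form of this statement: the excess in size controls the mean square distance from an equator to the fibre. The estimate holds for tubular neighbourhoods, uniformly as the radius tends to zero, and therefore also for the $(n-k)$-dimensional volume. In particular, every optimal map has a fibre containing an equator.\\
The main tool is a decomposition of the sphere into $k$-dimensional needles whose centres are sent into a single fibre by a diffeomorphism depending on the decomposition itself. It allows a first variation argument without any regularity of the fibres.
\end{abstract}

\tableofcontents

\section*{Introduction}

The waist inequality is a counterpart in higher codimension of the isoperimetric inequality on the sphere; see \cite{Guth} for an introduction. It states that a map $f:\Sp^n\to\R^k$, $1\le k<n$, has a fibre $F$ whose $(n-k)$-dimensional volume is at least that of an \emph{equator}, that is, of a great sphere $E$ of dimension $n-k$. For sufficiently regular maps this follows from Almgren's min-max theory \cite{Almgren,Gromov83}. Gromov \cite{Gromov03} later found a stronger statement, valid for all continuous maps: denoting by $\sigma$ the uniform probability measure and by $F+r$ the $r$-neighbourhood of $F$, some fibre satisfies
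\begin{equation}\label{eq:gromov}
\sigma(F+r)\ge\sigma(E+r)\qquad\text{for all }r>0.
\end{equation}
His argument, completed by Memarian \cite{Memarian}, combines convex localization \cite{GM} with a theorem of Borsuk--Ulam type. It has since been applied to convex bodies and to Gaussian measures, see for instance \cite{Klartag,AK17,AK20}.

In codimension one, the stability of such inequalities is well understood. The isoperimetric deficit controls the square of the distance from the optimal sets in Euclidean space \cite{FMP}, on the sphere \cite{BDF} and in Gauss space \cite{BBJ}, and there are similar estimates for $r$-neighbourhoods \cite{BJ}. Localization along one-dimensional needles was used to prove stability in \cite{CMM}. For $k\ge2$, we know of no quantitative version of the waist inequality on the sphere, and of no treatment of the case of equality for continuous maps. Min-max theory relies on compactness, so it gives no rate, and it requires the fibres to be cycles.

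In this paper we answer both questions. In Theorem~\ref{thm:main} we prove that, given $r_0<\pi/2$, every continuous $f:\Sp^n\to\R^k$ has a fibre $F$ such that
\begin{equation}\label{eq:intro}
\sigma(F+r)\ge\Bigl(1+c\fint_E\dist^2(\cdot,F)\Bigr)\,\sigma(E+r)\qquad\text{for all }0<r\le r_0,
\end{equation}
for a suitable equator $E$ and with $c=c(n,k,r_0)>0$. Since $c$ does not degenerate as $r\downarrow0$, we also obtain stability for the volume, understood as Minkowski content. If no fibre has volume larger than $(1+\delta)\haus^{n-k}(E)$, then an equator lies within $L^2$-distance $C\sqrt\delta$ of some fibre (Corollary~\ref{cor:volume}), and this rate is optimal. If instead no fibre has a larger $r$-neighbourhood than the equator, for a single $r\in(0,\pi/2)$, then some fibre is an equator (Corollary~\ref{cor:tubes}).

Let us explain why \eqref{eq:intro} does not follow by inspecting the proof of \eqref{eq:gromov}. In that proof $\sigma$ is written as an average of $k$-dimensional measures, the needles, centred on $F$, and each needle is compared with a hemisphere normal to an equator. Now cut an equator along a hyperplane perpendicular to it, and apply to one half a rotation fixing the normal to the hyperplane. The resulting broken equator has the same volume, and its normal hemispheres still partition the sphere. No comparison of single needles can rule it out. Our proof has three steps:
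\begin{itemize}
\item[1)] we choose the centres so that a needle which is almost optimal in the comparison is close to a full hemisphere, with a linear estimate;
\item[2)] we begin the decomposition with $n-k+1$ successive orthogonal cuts, and show that in each resulting cell almost optimal needles are almost parallel. The centres are then close to a broken equator which is determined by these first cuts;
\item[3)] to each broken equator we associate a diffeomorphism which enlarges it by an amount quadratic in the size of the breaks, and we insert this diffeomorphism in the Borsuk--Ulam problem.
\end{itemize}
The last step is in the spirit of the tightening procedure of Almgren and Pitts \cite{Pitts}. Our deformation, however, depends on finitely many cuts rather than on the fibre, and this is why continuity of $f$ is enough.

Section~\ref{sec:prel} introduces needles and orthant partitions. The estimates needed in steps 1) and 2) are proved in Section~\ref{sec:needles}, and the decomposition is built in Section~\ref{sec:dec}. Section~\ref{sec:main} contains the main results and step 3). In Appendix~\ref{sec:app} we adapt to our partitions the topological argument of \cite{Gromov03,Memarian}.

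Some questions are left open. Our constant is not explicit, because of a compactness argument in Lemma~\ref{lem:near}, and we do not determine its dependence on $n$ or its behaviour as $r_0\uparrow\pi/2$. We also do not know whether the fibre in \eqref{eq:intro} can be chosen independently of $r_0$.

\section{Preliminaries}\label{sec:prel}

We fix $1\le k<n$ and set $m:=n-k$. Given $r_0\in(0,\pi/2)$, we let $r_1<r_2$ divide $[r_0,\pi/2]$ into three equal parts. The letters $c,C$ denote positive constants depending only on $n,k,r_0$, which may change from line to line.

We write $\dist$ for the geodesic distance on $\Sp^n\subset\R^{n+1}$. Caps $B_r(x)$ and neighbourhoods $F+r$ are closed, and $\sigma_K$ is the normalized restriction of $\sigma$ to $K$. A linear subspace is identified with the orthogonal projection onto it, and matrices carry the Hilbert--Schmidt norm. We denote by $\|\cdot\|$ the total variation of a measure, by $\mathscr P(\Sp^n)$ the space of probability measures with the weak topology, and by $b(\nu)\in\R^{n+1}$ the barycentre of $\nu\in\mathscr P(\Sp^n)$.

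\subsection{Tubes and Minkowski content}

For an equator $E$ we set $V(r):=\sigma(E+r)$. On $[0,\pi/2]$ the derivative $V'$ is proportional to $\sin^{k-1}r\cos^mr$. Hence, for $0<r\le r_2$,
\begin{equation}\label{eq:V}
cr^k\le V(r)\le Cr^k,\qquad cr^{k-1}\le V'(r)\le Cr^{k-1},\qquad |V''(r)|\le Cr^{k-2}.
\end{equation}
The lower $m$-dimensional Minkowski content of a closed set $F\subset\Sp^n$ is
\[
\mathcal M(F):=\haus^m(\Sp^m)\liminf_{r\downarrow0}\frac{\sigma(F+r)}{V(r)}.
\]
We call $F$ \emph{rectifiable} if it is a Lipschitz image of a bounded subset of $\R^m$. In this case $\mathcal M(F)=\haus^m(F)$, by \cite[3.2.39]{Federer} applied in almost isometric charts.

\subsection{Needles}

To $\nu\in\mathscr P(\Sp^n)$ we associate the measure $\hat\nu$ on $\R^{n+1}$ given by
\[
\int G\di\hat\nu=\int\!\!\int_0^\infty G(Rx)R^n\di R\di\nu(x).
\]
Let $\mathcal N$ be the set of those $\nu$ for which
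\[
\hat\nu((1-t)A+tB)^{\frac1{n+1}}\ge(1-t)\hat\nu(A)^{\frac1{n+1}}+t\hat\nu(B)^{\frac1{n+1}}
\]
for all $t\in[0,1]$ and all compact $A,B$ of positive measure. It contains $\sigma_K$ whenever $K$ is a nonempty finite intersection of open hemispheres.

We use two results of Borell \cite{Borell74,Borell75}. First, $\mathcal N$ is weakly closed. Second, if $\nu\in\mathcal N$ then $\supp\hat\nu$ is a convex cone, and if this cone has dimension $l+1\le n$ then $\hat\nu$ has density $g^{n-l}$ with respect to the Lebesgue measure of its span, with $g$ concave on the cone. As $g$ is positively $1$-homogeneous,
\begin{equation}\label{eq:super}
g(x+q)\ge g(x)+g(q)\qquad\text{for all }x,q\in\supp\hat\nu.
\end{equation}
We say that $\nu\in\mathcal N$ is a \emph{needle} if its dimension $l$ is at most $k$.

Let $p\in\Sp^n$ and let $\Pi\subset p^\perp$ be a $k$-dimensional subspace. Let $H_{p,\Pi}$ be the open hemisphere formed by the points $x(s,\theta)=p\cos s+\theta\sin s$, with $0\le s<\pi/2$ and $\theta$ a unit vector of $\Pi$. The \emph{model needle} $\nu_{p,\Pi}$ is the law of $x(s,\theta)$ when $s$ has law $\mathrm dV$ and $\theta$ is uniform and independent of $s$. The measure $\hat\nu_{p,\Pi}$ has density proportional to $\la x,p\ra_+^m$ on $\R p\oplus\Pi$.

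If $\nu$ is concentrated on $H_{p,\Pi}$, its \emph{slice} $w$ is the image of $\la x,p\ra^{-n-1}\nu$ under $x(s,\theta)\mapsto\theta\tan s\in\Pi$, multiplied by the constant which makes the slice of $\nu_{p,\Pi}$ equal to the Lebesgue measure. For a needle, $w$ has density proportional to $g(p+\cdot)^{n-l}$ on its support. When $l=k$ this density, still denoted by $w$, is that of $\nu$ with respect to $\nu_{p,\Pi}$.

\begin{definition}
A \emph{marked needle} is a triple $(\nu,p,\Pi)$, where $\nu$ is a needle concentrated on $H_{p,\Pi}$ whose slice satisfies
\begin{equation}\label{eq:star}
w(tA)\ge t^kw(A)\qquad\text{for all Borel sets $A\subset\Pi$ and all }t\in(0,1].
\end{equation}
We set $\eps(r):=\nu(B_r(p))/V(r)-1$ and $\eps:=\eps(r_1)$.
\end{definition}

Condition \eqref{eq:star} says that, in the coordinates $(\log|v|,v/|v|)$, the measure $|v|^{-k}w$ is monotone under translations of the first variable. Therefore, unless $\nu=\delta_p$, we can write $\nu=w_s(\mathrm d\theta)\di V(s)$ for a nonincreasing family $(w_s)_{0<s<\pi/2}$ of finite measures on the unit sphere of $\Pi$. It follows that $\eps(r)$ is nonnegative and nonincreasing, which is the comparison behind \eqref{eq:gromov}. In particular no mass can escape to the boundary of the hemisphere, and marked needles form a compact set.

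\begin{lemma}\label{lem:basic}
If $(\nu,p,\Pi)$ is a marked needle and $\nu\ne\delta_p$, then
\[
\int_0^{\pi/2}\|w_s-w_{r_2}\|\di V(s)\le C\eps,\qquad \|w_{r/2}-w_{r_2}\|\le C\eps(r)\quad\text{for }0<r\le r_1.
\]
\end{lemma}

\begin{proof}
Let $\bar w(s)$ be the mass of $w_s$, so that $\|w_s-w_t\|=|\bar w(s)-\bar w(t)|$. The quantity $\psi(r):=\int_0^r(\bar w-1)\di V=\eps(r)V(r)$ is a concave function of $V(r)\in[0,1]$ which vanishes at both endpoints. Hence $\max\psi\le C\eps$, and $\psi(r/2)\le C\psi(r)$ for $r\le r_1$. Now $\int|\bar w-1|\di V=2\max\psi$, and by monotonicity
\[
-\frac{\psi(r_2)}{1-V(r_2)}\le\bar w(r_2)-1\le\eps,\qquad \bar w(r/2)-1\le\eps(r/2)\le C\eps(r).
\]
Since $\eps\le\eps(r)$, both estimates follow.
\end{proof}

\subsection{Orthant partitions}

A \emph{node of depth $j$} is a word $v\in\{+,-\}^j$. A family of unit vectors $u_v\in\R^{n+1}$, indexed by the nodes of depth less than $J$, defines cells by
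\[
K_\emptyset:=\Sp^n,\qquad K_{v\pm}:=K_v\cap\{\pm\la x,u_v\ra>0\}.
\]
The \emph{flip} at $v$ replaces $u_v$ by $-u_v$ and exchanges the two subtrees below $v$. It only relabels the cells.

\begin{definition}
An \emph{orthant partition} $\mathcal O$ is such a family with $J=m+1$, in which each $u_v$ is orthogonal to the vectors attached to the ancestors of $v$.
\end{definition}

We reserve the letter $\omega$ for nodes of depth $m+1$. Each cell $K_\omega$ has the form $\{\la x,e_i\ra>0,\ 0\le i\le m\}$, where $e_i$ is, up to sign, the vector attached to the ancestor of depth $i$. The orthogonal complement $W_\omega$ of $e_0,\dots,e_m$ has dimension $k$ and, setting $\Delta_\omega:=K_\omega\cap W_\omega^\perp$,
\begin{equation}\label{eq:disint}
\sigma_{K_\omega}=\fint_{\Delta_\omega}\nu_{q,W_\omega}\di\haus^m(q).
\end{equation}
The union of the simplices $\Delta_\omega$ is the broken equator mentioned in the introduction.

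\section{Rigidity of almost optimal needles}\label{sec:needles}

In this section we show that needles which are almost optimal in the comparison with the model are close to it, and that they are almost parallel if they decompose a cell $K_\omega$.

\begin{theorem}\label{thm:needle}
There exist $\kappa=\kappa(n,k,r_0)\in(0,1)$ and a continuous map $z:\mathscr P(\Sp^n)\times\Sp^n\to\Sp^n$ such that every marked needle $(\nu,p,\Pi)$ satisfies one of the following, with $z=z(\nu,p)$:
\begin{itemize}
\item[(a)] $\nu(B_r(z))\ge(1+\kappa)V(r)$ for all $r\in(0,r_1]$;
\item[(b)] $z=p$, $\eps\le1$ and $\nu=w\,\nu_{p,\Pi}$, with $w\le1+C\eps$ everywhere and $|w-1|\le C\eps$ on $B_{r_1}(p)$.
\end{itemize}
\end{theorem}

We call $z$ the \emph{centre} of the needle. We define its \emph{deficit} by $\eps_*:=\eps$ if (b) holds and $\eps_*:=1$ otherwise. In both cases
\begin{equation}\label{eq:TV}
\|\nu-\nu_{p,\Pi}\|+\dist(z,p)\le C\eps_*.
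\end{equation}

\begin{theorem}\label{thm:parallel}
Let $K_\omega$ be a cell of an orthant partition and let $(\nu,p,\Pi)$ be a random marked needle with $\EE\nu=\sigma_{K_\omega}$. Then
\[
\EE|\Pi-W_\omega|^2\le C\,\EE\eps_*.
\]
\end{theorem}

\begin{remark}
One cannot always take $z=p$ in Theorem~\ref{thm:needle}. If $\Gamma\subset\Pi$ is a convex cone with nonempty interior, the normalized restriction of $\nu_{p,\Pi}$ to $\{\theta\in\Gamma\}$ has $\eps(r)\equiv0$. We gain mass for these needles by moving $p$ slightly towards the barycentre. For Gaussian measures a convenient centre comes from Caffarelli's contraction theorem, but no spherical analogue is available, see \cite[Remark 2.2]{AK20}.
\end{remark}

The proof of Theorem~\ref{thm:needle} requires three lemmas. We write $b=b(\nu)$ and
\[
\beta:=b-\la b,p\ra p,\qquad p_t:=\frac{p+tb}{|p+tb|},\qquad N(q,r):=\frac{\nu(B_r(q))}{V(r)}.
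\]

\begin{lemma}\label{lem:near}
There exist $\eps_0,\beta_0>0$ such that every marked needle with $\eps\le\eps_0$ and $|\beta|\le2\beta_0$ has a density $w$ satisfying the bounds in (b). In particular $|\beta|\le C\eps$.
\end{lemma}

\begin{proof}
Suppose first that $\eps=0$ and $\beta=0$. By Lemma~\ref{lem:basic}, $w_s$ does not depend on $s$. So equality holds in \eqref{eq:star}, and the support of the slice is a convex cone $\Gamma$. Since $\int\theta\di w_s=0$, this cone is a linear subspace. The nonnegative concave function $g(p+\cdot)$ is then constant on $\Gamma$, and equality in \eqref{eq:star} forces $\dim\Gamma=k$. Thus $\nu=\nu_{p,\Pi}$.

By compactness, if $\eps_0,\beta_0$ are small then $\nu$ is weakly close to $\nu_{p,\Pi}$. It then has dimension $k$ and, $w^{1/m}$ being concave on its support, $1/2\le w\le2$ on the ball of $\Pi$ with radius $R_2:=\tan r_2$. On this ball $\phi:=w(0)^{1/m}-w^{1/m}$ is convex, vanishes at the origin, and is nonnegative by \eqref{eq:star}. With $R_1:=\tan(r_1/2)$, convexity gives
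\[
\phi(R_2\theta)\le C\bigl(\phi(R_2\theta)-\phi(R_1\theta)\bigr)\le C\bigl(w(R_1\theta)-w(R_2\theta)\bigr).
\]
By Lemma~\ref{lem:basic}, the mean of the right hand side over $\theta$ is at most $C\eps$. Since $\phi$ is subharmonic, $\phi\le C\eps$ on the ball of radius $\tan r_1$. Hence $0\le w(0)-w\le C\eps$ on $B_{r_1}(p)$. The mean of $w$ on this cap is $1+\eps$, and $w\le w(0)$ everywhere, so the bounds in (b) follow. They imply $|\beta|\le\|\nu-\nu_{p,\Pi}\|\le C\eps$.
\end{proof}

We fix $\beta_0$, and keep the freedom to decrease $\eps_0$. In particular we assume that $\eps\le\eps_0$ implies $\eps\le1$ and $\nu\neq\delta_p$, and that $|\beta|\le\beta_0$ under the assumptions of Lemma~\ref{lem:near}.

\begin{lemma}\label{lem:push}
Let $\nu$ be a needle, $q\in\Sp^n$, $0\le t\le c$ and $q':=(q+tb)/|q+tb|$. For every $r\in(0,r_1]$ there is $r'\in[r/2,r]$ such that $N(q',r)\ge(1-Ct)N(q,r')$.
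\end{lemma}

\begin{proof}
Since $b\in\supp\hat\nu$, the injective map $T(x):=x+t|x|b$ sends this cone into itself, and by \eqref{eq:super} it does not decrease the density. Its Jacobian on the span of the cone is at least $1-t$, and $|T(x)|\le(1+t)|x|$. Hence the induced map $\bar T$ on $\Sp^n$ satisfies $(1+t)^{n+1}\nu(\bar TA)\ge(1-t)\nu(A)$ for Borel sets $A$. Moreover $\bar T$ is $(1+Ct)$-Lipschitz and $\bar Tq=q'$. It remains to take $A=B_{r'}(q)$ with $r'=r/(1+Ct)$ and to use \eqref{eq:V}.
\end{proof}

\begin{lemma}\label{lem:gain}
If $\eps_0$ is small enough, there exists $M\ge1$ such that every marked needle with $\eps\le\eps_0$ and $|\beta|\ge2\beta_0$ satisfies
\[
N(p_t,r)\ge1+c\,\frac tr\qquad\text{for }0<r\le r_1,\quad 0<t\le\frac rM.
\]
\end{lemma}

\begin{proof}
Set $u:=\beta/|\beta|$. Since $\beta=\int\sin s\int\theta\di w_s\di V(s)$, Lemma~\ref{lem:basic} gives $\int\la\theta,u\ra\di w_{r_2}\ge2\beta_0-C\eps_0\ge\beta_0$.

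The point $p_t$ lies in the direction $u$ from $p$, at a distance $a\in[ct,t]$. For $M$ large and $s\ge r/2$, Taylor's formula gives $\dist(p_t,x(s,\theta))\le s-a\la\theta,u\ra+Ca^2/r$. Therefore $B_r(p_t)$ contains all points $x(s,\theta)$ with
\[
s\le r+ah(\theta),\qquad h(\theta):=\la\theta,u\ra-Ca/r.
\]
We may assume that $|h|\le2$ and $[r-2a,r+2a]\subset[r/2,r_2]$. For $s$ in this interval, $w_s-w_{r_2}$ is a nonnegative measure of mass at most $C\eps(r)$. Using \eqref{eq:V} we get
\begin{align*}
\nu(B_r(p_t))-\nu(B_r(p))&\ge\int\bigl(V(r+ah)-V(r)\bigr)\di w_{r_2}-C\eps(r)\bigl(V(r)-V(r-2a)\bigr)\\
&\ge aV'(r)\bigl(\beta_0-C/M-C\eps(r)\bigr).
\end{align*}
Now $\nu(B_r(p))=(1+\eps(r))V(r)$ and $ct/r\le aV'(r)/V(r)\le C/M$. For $M$ large the term containing $\eps(r)$ is absorbed, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:needle}]
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\beta_0]$ and to $1$ on $[2\beta_0,\infty)$. For a small $\lambda>0$ we define $z(\nu,p):=p_{\lambda\chi(|\beta|)}$, which is continuous on $\mathscr P(\Sp^n)\times\Sp^n$.

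If $\eps\le\eps_0$ and $|\beta|\le2\beta_0$, then $|\beta|\le\beta_0$, so $z=p$ and (b) holds by Lemma~\ref{lem:near}.

If $\eps>\eps_0$, Lemma~\ref{lem:push} gives $N(z,r)\ge(1-C\lambda)(1+\eps_0)$ for $r\le r_1$.

In the remaining case $z=p_\lambda$ and Lemma~\ref{lem:gain} applies. For $r\ge M\lambda$ it gives $N(z,r)\ge1+c\lambda$. For $r<M\lambda$ we set $t:=r/(2M)$ and note that $z$ is a positive multiple of $p_t+t'b$ for some $t'\in[0,\lambda]$. Lemmas~\ref{lem:push} and~\ref{lem:gain} then give
\[
N(z,r)\ge(1-C\lambda)N(p_t,r')\ge(1-C\lambda)\Bigl(1+\frac c{2M}\Bigr).
\]
Thus (a) holds in the last two cases once $\lambda$, and then $\kappa$, are chosen small enough.
\end{proof}

We turn to Theorem~\ref{thm:parallel}. A tilted model needle crosses the walls of the cell, but for $m\ge2$ it does so with too little mass to give a quadratic estimate. We use instead that its density is strictly subharmonic in the directions of $W_\omega$, along which the measure of the cell is invariant.

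\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
We write $K=K_\omega$ and $W=W_\omega$, and note that $|\Pi-W|^2=2\sum_i|\Pi e_i|^2$. Almost surely $\nu$ is concentrated on $K$, so $\nu_{p,\Pi}(\la x,e_i\ra<0)\le C\eps_*$ by \eqref{eq:TV}. On the other hand $\la x(s,\theta),e_i\ra<0$ when $\la\theta,e_i\ra\le-|\Pi e_i|/2$ and $\cos s<|\Pi e_i|/4$, and these points have $\nu_{p,\Pi}$-measure at least $c|\Pi e_i|^{m+1}$. Therefore
\begin{equation}\label{eq:rough}
|\Pi-W|\le C\eps_*^{1/(m+1)}.
\end{equation}
This proves the theorem for $m=1$.

Let $m\ge2$. The vectors $e_i+\sum_je_j$, $0\le i\le m$, form a basis of $W^\perp$, so it suffices to show that $\EE|\Pi e|^2\le C\,\EE\eps_*$ when $e$ is one of them. Consider the linear map
\[
L:\R^{n+1}\to W\times\R,\qquad Lx=(y,t):=(Wx,\la x,e\ra),
\]
which satisfies $|Lx|\ge c$ on $K$.

The barycentre of $\nu_{p,\Pi}$ is a fixed positive multiple of $p$, so $\la p,e_i\ra\ge-C\eps_*$ for all $i$. Also $|Wp|\le|\Pi-W|$. In view of \eqref{eq:rough}, there is a constant $\eps_1>0$ with the following properties whenever $\eps_*\le\eps_1$. We have $\la p,e\ra\ge1/2$. The restriction of $L$ to $\R p\oplus\Pi$ is invertible, with inverse bounded by $C$. Finally $L\Pi=\{t+\la h,y\ra=0\}$ for some $h\in W$ with $|\Pi e|\le|h|\le1/2$. For these needles
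\[
L_\sharp\hat\nu_{p,\Pi}=a_0\,(t+\la h,y\ra)_+^m\di y\di t,\qquad\text{with }a_0\ge c.
\]

Fix smooth nonzero functions $\xi,\zeta\ge0$, with $\xi$ radial and supported in the unit ball of $W$, and $\zeta$ supported in $[1,2]$. Let $G(x):=\Delta\xi(y)\,\zeta(t)$. If $\eps_*\le\eps_1$, an integration by parts gives
\[
\int G\di\hat\nu_{p,\Pi}=a_0\,m(m-1)|h|^2\int\xi(y)\zeta(t)(t+\la h,y\ra)^{m-2}\di y\di t\ge c|\Pi e|^2.
\]
The function $\tilde G(x):=\int_0^\infty G(Rx)R^n\di R$ is bounded by $C|Lx|^{-n-1}$. Hence it is bounded on $K$, and also on $H_{p,\Pi}$ when $\eps_*\le\eps_1$. By \eqref{eq:TV} we obtain
\[
\int\tilde G\di\nu\ge c|\Pi e|^2-C\eps_*,
\]
an inequality which is trivial for $\eps_*>\eps_1$ if $C$ is large. The expectation of the left hand side is $\int G\di\hat\sigma_K$. It vanishes because $\hat\sigma_K$ is invariant under translations along $W$ and $\int\Delta\xi=0$.
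\end{proof}

\section{Decomposition of the sphere into needles}\label{sec:dec}

We now construct the decomposition. The general scheme, including the use of approximate maxima of the density as centres, is that of \cite{Gromov03,Memarian}. The additional features are the initial orthant partition and the freedom to deform the centres in terms of it.

\begin{theorem}\label{thm:dec}
Let $f:\Sp^n\to\R^k$ be continuous. For every orthant partition $\mathcal O$ let a map $\Phi_{\mathcal O}:\Sp^n\to\Sp^n$ be given, so that $\Phi_{\mathcal O}(x)$ is jointly continuous and is unchanged by flips. Then there exist $y\in\R^k$, an orthant partition $\mathcal O$, a random node $\omega$ and a random marked needle $(\nu,p,\Pi)$ such that:
\begin{itemize}
\item[(i)] $\omega$ is uniformly distributed and $\EE[\nu\,|\,\omega]=\sigma_{K_\omega}$; in particular $\EE\nu=\sigma$;
\item[(ii)] $f\bigl(\Phi_{\mathcal O}(z(\nu,p))\bigr)=y$ almost surely.
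\end{itemize}
\end{theorem}

For $\nu\in\mathcal N$ and $\rho>0$ we set
\[
G^\nu_\rho(x):=\int e^{-|x-x'|^2/2\rho^2}\di\hat\nu(x').
\]
This function is continuous in $(\nu,x)$, and log-concave in $x$ by Pr\'ekopa's theorem \cite{Prekopa}. Before proving Theorem~\ref{thm:dec} we show that its maxima produce marked needles as $\rho\downarrow0$.

\begin{lemma}\label{lem:mode}
Let $\nu_j$ be needles, let $\rho_j\downarrow0$, and let $p_j\in\Sp^n$ maximize $G_j:=G^{\nu_j}_{\rho_j}$ on the closed unit ball. If $(\nu_j,p_j)\to(\nu,p)$, then $(\nu,p,\Pi)$ is a marked needle for some $\Pi$.
\end{lemma}

\begin{proof}
We have $\nabla\log G_j(p_j)=\lambda_jp_j$ with $\lambda_j\ge0$. By \eqref{eq:super}, $G_j$ is nondecreasing in every direction of $\supp\hat\nu_j$, and it is unbounded. Being log-concave, it has no critical point. Thus $\lambda_j>0$ and $\la x,p_j\ra\ge0$ on $\supp\nu_j$.

Moreover $(1+\rho_j^2\lambda_j)p_j$ is the barycentre of a probability measure concentrated on $\supp\hat\nu_j$, so $p_j\in\supp\nu_j$. Contracting the unit ball towards $p_j$, we get from the definition of $\mathcal N$ that $\nu_j(B_r(p_j))\ge cr^{n+1}$ for $r\le1$. Hence $p\in\supp\nu$. Since $\hat\nu$ is absolutely continuous on its span, $\nu(p^\perp)=0$.

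Up to a subsequence, and to rotations converging to the identity, we may assume that $p_j=p$ and that all $\nu_j$ are supported in a fixed space $\R p\oplus\Pi$. Then $\nu$ is a needle concentrated on $H_{p,\Pi}$, and it remains to check \eqref{eq:star}.

The function $v\mapsto G_j(p+v)$ is log-concave on $\Pi$ and critical at $0$, so it is radially nonincreasing. Hence the measures $w^j:=(2\pi\rho_j^2)^{-(k+1)/2}G_j(p+v)\di v$ satisfy \eqref{eq:star}. Let $\psi\in C_c(\Pi)$, and let $\varphi_j$ denote the Gaussian density of variance $\rho_j^2$, on $\R$ or on $\Pi$. Then $\int\psi\di w^j=\int\Psi_j\di\nu_j$, where
\[
\Psi_j(x):=\int_0^\infty\varphi_j(R\la x,p\ra-1)\,(\psi*\varphi_j)(R\,\Pi x)\,R^n\di R.
\]
On the closure of $H_{p,\Pi}$ these functions converge uniformly to $\la x,p\ra^{-n-1}\psi(\Pi x/\la x,p\ra)$, extended by zero on the boundary. Indeed, near the boundary one of the first two factors in the integral is exponentially small for every $R$. So $w^j$ converges vaguely to a multiple of the slice of $\nu$, and \eqref{eq:star} passes to the limit.
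\end{proof}

For $J>m+1$, let $\mathcal P_J$ be the space of families $(u_v)$, indexed by the nodes of depth less than $J$, which start with an orthant partition and satisfy
\[
\la u_v,b(\sigma_{K_v})\ra=0\qquad\text{for all nodes $v$ of depth larger than $m$.}
\]
By induction, all cells of positive depth are nonempty, have nonzero barycentre, and depend continuously in measure on the family.

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
\textbf{Step 1.} Fix $\rho>0$ and let $K$ be a cell of positive depth. The function $G^{\sigma_K}_\rho$ is strictly increasing in the directions of $K$. Its maximizers on the unit ball thus form a convex subset of $\Sp^n$, that is, a single point $p_\rho(K)$. By uniqueness, this point depends continuously on $K$.

Let $\mathcal L$ be the finite set of coordinate projections $\R^{n+1}\to\R^{m-1}$, and let $(L_j)_{j>m}$ run periodically through $\mathcal L$. For nodes $v$ of depth $J$ we set
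\[
h_v:=f\bigl(\Phi_{\mathcal O}(z(\sigma_{K_v},p_\rho(K_v)))\bigr),
\]
where $\mathcal O$ is the initial orthant partition. Proposition~\ref{prop:BU} gives an element of $\mathcal P_J$ for which all $h_v$ have the same value $y$, and $L_ju_v=0$ at all nodes of depth $j$ with $m<j<J$.

\textbf{Step 2.} Let $x$ be a random point with law $\sigma$. Let $K^j$ be the cell of depth $j$ containing it, $b^j$ its barycentre, and $u^j$ the vector which cuts it. Then $(b^j)$ is a martingale in the unit ball. For $j>m$ the sign of $\la\cdot,u^j\ra$ is constant on $K^{j+1}$ and $\la b^j,u^j\ra=0$, so
\[
\EE|\la x,u^j\ra|=\EE|\la b^{j+1}-b^j,u^j\ra|,\qquad\text{whence}\qquad\sum_{m<j<J}\bigl(\EE|\la x,u^j\ra|\bigr)^2\le1.
\]
For $L\in\mathcal L$ consider the continuous function
\[
q_L(\nu):=\min\Bigl\{\int|\la x,u\ra|\di\nu(x):\ |u|=1,\ Lu=0\Bigr\}.
\]
We have $\EE\,q_L(\sigma_{K^J})\le\EE|\la x,u^j\ra|$ whenever $m<j<J$ and $L_j=L$. Therefore $\EE\,q_L(\sigma_{K^J})\to0$ as $J\to\infty$.

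\textbf{Step 3.} Let $\omega$ be the label of $K^{m+1}$. Along a subsequence $J\to\infty$, the partitions $\mathcal O$, the values $y$ and the laws of $(\omega,\sigma_{K^J},p_\rho(K^J))$ converge. The limit is a random triple $(\omega,\nu,p)$ with $\nu\in\mathcal N$ which satisfies (i) and (ii). On the support of its law, $p$ maximizes $G^\nu_\rho$ on the unit ball and $q_L(\nu)=0$ for all $L\in\mathcal L$.

The last condition says that no $L\in\mathcal L$ is injective on $(\supp\nu)^\perp$. This subspace then has dimension at least $m$, so $\nu$ is a needle.

Finally we pass to the limit in the same way along a sequence $\rho\downarrow0$. Properties (i) and (ii) persist. Each point of the support of the limit law is a limit of points of the supports of the approximating laws, so Lemma~\ref{lem:mode} applies to it. Any $k$-dimensional $\Pi\subset p^\perp$ with $\supp\nu\subset\R p\oplus\Pi$ gives a marked needle, and we choose one measurably.
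\end{proof}

\section{Stability of the waist inequality}\label{sec:main}

We can now state our main result. The measure $\mu$ in the statement locates the part of the fibre which accounts for the lower bound.

\begin{theorem}\label{thm:main}
Let $1\le k<n$ and $r_0\in(0,\pi/2)$. There exists $c=c(n,k,r_0)>0$ with the following property. For every continuous $f:\Sp^n\to\R^k$ there are a fibre $F=f^{-1}(y)$, an equator $E$ and a probability measure $\mu$ on $F$ such that, for all $r\in(0,r_0]$,
\begin{equation}\label{eq:main}
\sigma(F+r)\ge\Bigl(1+c\fint_E\dist^2(\cdot,F)\di\haus^m+c\int\dist^2(\cdot,E)\di\mu\Bigr)\,\sigma(E+r).
\end{equation}
Moreover, for the same radii and every closed set $S\subset F$,
\begin{equation}\label{eq:local}
\sigma(S+r)\ge\bigl(1-2\mu(F\setminus S)\bigr)\,\sigma(E+r).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:volume}
Let $f:\Sp^n\to\R^k$ be continuous and let $\delta\ge0$. Assume that $\mathcal M(f^{-1}(y))\le(1+\delta)\haus^m(\Sp^m)$ for all $y$. Then there are a fibre $F$ and an equator $E$ with
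\[
\int_E\dist^2(\cdot,F)\di\haus^m\le C(n,k)\,\delta.
\]
In particular $E\subset F$ if $\delta=0$. If the fibres are rectifiable, for instance if $f$ is real analytic, then also
\[
\int_F\dist^2(\cdot,E)\di\haus^m\le C(n,k)\,\delta.
\]
\end{corollary}

\begin{proof}
Take $r_0=1$ and let $r\downarrow0$ in \eqref{eq:main}. Both integrals there are at most $C\delta$, which gives the first estimate. In the rectifiable case, \eqref{eq:local} with $S=F\cap(E+s)$ gives
\[
\haus^m\bigl(F\setminus(E+s)\bigr)\le\haus^m(\Sp^m)\bigl(\delta+2\mu(\dist(\cdot,E)>s)\bigr).
\]
We conclude by integrating against $2s\di s$ on $[0,\pi/2]$.
\end{proof}

\begin{corollary}\label{cor:tubes}
Let $f:\Sp^n\to\R^k$ be continuous, $0<r\le r_0<\pi/2$ and $\delta\ge0$. Assume that $\sigma(f^{-1}(y)+r)\le(1+\delta)V(r)$ for all $y$. Then there are a fibre $F$ and an equator $E$ with
\[
\sigma\bigl((F+r)\,\triangle\,(E+r)\bigr)\le\Bigl(\delta+C\frac{\sqrt\delta}r\Bigr)V(r).
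\]
If $\delta=0$, then $F=E$.
\end{corollary}

\begin{proof}
A point at distance $s$ from $q\in E$ belongs to $F+r$ if $s\le r-\dist(q,F)$. Hence, by \eqref{eq:V} and \eqref{eq:main},
\[
\sigma\bigl((E+r)\setminus(F+r)\bigr)\le C\frac{V(r)}r\fint_E\dist(\cdot,F)\le C\frac{V(r)}r\sqrt\delta,
\]
and the estimate follows. If $\delta=0$ then $E\subset F$. Since $r<\pi/2$, a point of $F\setminus E$ would give $\sigma(F+r)>V(r)$.
\end{proof}

\begin{remark}[Optimality of the exponent]
Let $W\simeq\R^k$ be a subspace and $E_0:=\Sp^n\cap W^\perp$. Let $\Psi_\tau$ be the flow of a smooth vector field equal to $he$ on $E_0$, where $e\in W$ is a unit vector and $h\ne0$ is a spherical harmonic of degree two. Consider $f_\tau:=W\circ\Psi_\tau^{-1}$ for small $\tau>0$.

Near $(y,\tau)=(0,0)$ the volume of $f_\tau^{-1}(y)$ is smooth, with a critical point at the origin and negative definite Hessian in $y$. For $y$ away from $0$ it is smaller than $\haus^m(\Sp^m)$. So the assumption of Corollary~\ref{cor:volume} holds with $\delta=C\tau^2$.

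In the coordinates $(x-Wx,Wx)/|x-Wx|\in E_0\times W$, the equators close to $E_0$ are graphs of linear maps, and the fibres close to $E_0$ are graphs of $y+\tau he+O(\tau^2+|y|^2)$. Since $h$ is orthogonal to affine functions, $\int_E\dist^2(\cdot,F)\ge c\tau^2$ for these pairs. For all other pairs this integral is bounded below. Thus the linear dependence on $\delta$ in Corollary~\ref{cor:volume}, and with it the exponent in \eqref{eq:main}, cannot be improved.
\end{remark}

It remains to prove Theorem~\ref{thm:main}. We first compute the effect of a small deformation on a single needle, and then choose the deformation.

Let $X$ be a $C^2$ vector field on $\Sp^n$ with $\eta:=\|X\|_{C^2}$ small. Then $\Phi(x):=(x+X(x))/|x+X(x)|$ is a $(1+C\eta)$-bi-Lipschitz diffeomorphism, with Jacobian $J\Phi=1+\dv X+O(\eta^2)$. For $0<r\le r_0$ we define $\Lambda_r(p,\Pi)$ by
\begin{equation}\label{eq:Lambda}
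V(r)\Lambda_r(p,\Pi):=\int_{B_r(p)}\dv X\di\nu_{p,\Pi}-V'(r)\fint\la X(x(r,\theta)),\partial_sx(r,\theta)\ra\di\theta.
\end{equation}

\begin{lemma}\label{lem:variation}
If $\eta\le c$, then $|\Lambda_r|\le C\eta$ and $\Lambda_r$ is $C\eta$-Lipschitz in $(p,\Pi)$. Moreover, every marked needle with centre $z$ satisfies, for $0<r\le r_0$,
\begin{equation}\label{eq:single}
\int_{\{\dist(\Phi(\cdot),\Phi(z))\le r\}}J\Phi\di\nu\ge V(r)\Bigl(1+\frac\kappa2\eps_*+\Lambda_r(p,\Pi)-C\eta^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Set
\[
D(s,\theta):=\la X(x(s,\theta)),\partial_sx\ra-\la X(p),\theta\ra=\int_0^s\la\nabla_{\partial_sx}X,\partial_sx\ra.
\]
As $\theta$ has mean zero, the last average in \eqref{eq:Lambda} equals $\fint D(r,\theta)\di\theta$. By \eqref{eq:V}, $\Lambda_r$ is then a combination, with bounded coefficients, of averages of first derivatives of $X$. This gives the first two claims, since two pairs $(p,\Pi)$ and $(p',\Pi')$ differ by an orthogonal map within distance $C(|p-p'|+|\Pi-\Pi'|)$ of the identity.

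Let $A$ be the domain of integration in \eqref{eq:single}. It satisfies $B_{(1-C\eta)r}(z)\subset A\subset B_{(1+C\eta)r}(z)\subset B_{r_1}(z)$. In case (a) of Theorem~\ref{thm:needle}, the left hand side is therefore at least $(1+\kappa-C\eta)V(r)$, which implies \eqref{eq:single} for $\eta$ small.

In case (b) we have $z=p$. The first variation formula gives, for $s\le r_1$,
\[
\dist\bigl(\Phi(x(s,\theta)),\Phi(p)\bigr)=s+D(s,\theta)+O(\eta^2s).
\]
To check the error term, replace $X$ by $tX$: the chord joining the two points has length comparable to $s$, and its first and second derivatives in $t$ are $O(\eta s)$ and $O(\eta^2s)$. Since $|\partial_sD|\le C\eta$, the set $A$ contains all $x(s,\theta)$ with $s\le r-D(r,\theta)-C\eta^2r$. Consequently
\[
\int_AJ\Phi\di\nu_{p,\Pi}\ge V(r)\bigl(1+\Lambda_r(p,\Pi)-C\eta^2\bigr).
\]
On the other hand $|w-1|\le C\eps$ on $B_{r_1}(p)$, so
\[
\int_AJ\Phi\,(w-1)\di\nu_{p,\Pi}\ge\int_{B_r(p)}(w-1)\di\nu_{p,\Pi}-C\eta\eps V(r)\ge(1-C\eta)\eps V(r).
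\]
Adding the two inequalities gives \eqref{eq:single}.
\end{proof}

Let $\mathcal O$ be an orthant partition and let $v$ be a node of depth $j\le m$, with cell $K_v=\{\la x,e_i\ra>0,\ i<j\}$. Let $W_{v\pm}$ be the average of the projections $W_\omega$ over the nodes $\omega$ beginning with $v\pm$, and set
\[
D_v:=W_{v+}-W_{v-},\qquad \phi_v(x):=\prod_{i<j}\la x,e_i\ra_+^3,\qquad \alpha^2:=\sum_v|D_v|^2.
\]
The number $\alpha\le C$ measures how much the equator is broken. Indeed, the average changes by $\pm D_v/2$ when we pass from $v$ to one of its children, so
\begin{equation}\label{eq:broken}
|W_\omega-W_{\omega'}|\le C\alpha\qquad\text{for all }\omega,\omega'.
\end{equation}
We let $Y_{\mathcal O}$ be the component tangent to $\Sp^n$ of
\[
\sum_v\phi_v(x)\,\la D_vx,x\ra\,u_v.
\]
This field depends continuously on $\mathcal O$ and satisfies $\|Y_{\mathcal O}\|_{C^2}\le C\alpha$. It is unchanged by flips, because the flip at $v$ changes the sign of both $D_v$ and $u_v$.

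\begin{proposition}\label{prop:flux}
If $X=tY_{\mathcal O}$ with $t>0$, then for all $r\in(0,r_0]$
\[
\bar\Lambda_r:=\sum_\omega\sigma(K_\omega)\fint_{\Delta_\omega}\Lambda_r(q,W_\omega)\di\haus^m(q)\ge c\,t\,\alpha^2.
\]
\end{proposition}

\begin{proof}
Let $T_\omega:=K_\omega\cap\{|W_\omega x|<\sin r\}$. By \eqref{eq:disint}, the two terms in \eqref{eq:Lambda} average to the integral of $\dv X$ on $T_\omega$ and to the flux of $X$ through $\{|W_\omega x|=\sin r\}$. By the divergence theorem, $\haus^n(\Sp^n)V(r)\bar\Lambda_r$ is then the sum, over all $\omega$ and $i$, of the outward fluxes of $X$ through the walls $\Sigma_{\omega,i}:=\partial T_\omega\cap\{\la x,e_i\ra=0\}$, whose outer normal is $-e_i$.

Consider the term of $Y_{\mathcal O}$ attached to a node $v$ of depth $j$. We may assume $j<m$, since $D_v=0$ when $j=m$. The function $\phi_v$ vanishes on $\overline T_\omega$ unless $\omega$ begins with $v$, and in that case it vanishes on $\Sigma_{\omega,i}$ for $i<j$. For $i>j$ we have $\la u_v,e_i\ra=0$. Only $\Sigma_{\omega,j}$ is left, and the flux through it is $\mp I_\omega$ if $\omega$ begins with $v\pm$, where
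\[
I_\omega:=\int_{\Sigma_{\omega,j}}\phi_v\,\la D_vx,x\ra\di\haus^{n-1}.
\]

The matrix $D_v$ is traceless and annihilates $e_0,\dots,e_j$, so $\sum_{i>j}\la D_ve_i,e_i\ra=-\tr(D_vW_\omega)$. The wall and the weight $\phi_v$ are invariant under the orthogonal group of $W_\omega$ and under permutations of $e_{j+1},\dots,e_m$. Hence
\[
I_\omega=-\gamma_j(r)\tr(D_vW_\omega)+\gamma_j'(r)\sum_{j<i<l\le m}\la D_ve_i,e_l\ra,
\]
with coefficients independent of $\omega$, and
\[
\gamma_j(r)=\int_{\Sigma_{\omega,j}}\phi_v\,\Bigl(\frac1{m-j}\sum_{i>j}\la x,e_i\ra^2-\frac{|W_\omega x|^2}k\Bigr)\di\haus^{n-1}.
\]
The mixed terms cancel when we sum over the $\omega$ beginning with $v+$, or with $v-$. Indeed, once the ancestor of depth $l$ is fixed, $e_i$ is fixed and $e_l$ takes two opposite values equally often. Therefore the total flux of the term attached to $v$ is
\[
2^{m-j}\gamma_j(r)\tr\bigl(D_v(W_{v+}-W_{v-})\bigr)=2^{m-j}\gamma_j(r)|D_v|^2.
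\]

It remains to show that $\gamma_j(r)\ge cV(r)$. Fix the coordinates along $e_0,\dots,e_{j-1}$, so that the remaining ones range over a sphere of some radius $R$; their signs play no role. On this sphere the expression in brackets has mean zero and is a strictly decreasing function of $|W_\omega x|$. Its integral over $\{|W_\omega x|<\sin r\}$ is thus nonnegative, and it is positive if $R>\sin r$. So the continuous function $\gamma_j$ is positive on $(0,\pi/2)$. As $r\downarrow0$, the ratio $\gamma_j(r)/r^k$ has a positive limit, since the second term in brackets is $O(r^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t>0$ be a small number, to be fixed below; until then the constants do not depend on it. Let $\Phi_{\mathcal O}$ be the diffeomorphism associated with $X=tY_{\mathcal O}$, so that $\eta\le Ct\alpha$. We apply Theorem~\ref{thm:dec} and write $\Phi=\Phi_{\mathcal O}$, $F:=f^{-1}(y)$ and $\bar\eps:=\EE\eps_*$. The random point $Z:=\Phi(z(\nu,p))$ belongs to $F$, and we let $\mu$ be its law. Theorem~\ref{thm:parallel}, applied in each cell, gives
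\begin{equation}\label{eq:par}
\EE|\Pi-W_\omega|^2\le C\bar\eps.
\end{equation}

\textbf{Step 1.} We compare $\EE\Lambda_r(p,\Pi)$ with $\bar\Lambda_r$. For a $k$-dimensional subspace $W$ set $A_W:=\{x\in\Sp^n:|Wx|\le1/2\}$, and let $\pi_W(x):=(x-Wx)/|x-Wx|$ on $A_W$. Since $x-\Pi x$ is a positive multiple of $p$ on $H_{p,\Pi}$,
\begin{equation}\label{eq:foot}
|\pi_W(x)-p|\le C|\Pi-W|\qquad\text{for all }x\in A_W\cap H_{p,\Pi}.
\end{equation}
Moreover $|\nu(A_W)-V(\pi/6)|\le C(\eps_*+|\Pi-W|)$ by \eqref{eq:TV}. Using the bounds on $\Lambda_r$ in Lemma~\ref{lem:variation}, we get
\[
\Bigl|V(\pi/6)\Lambda_r(p,\Pi)-\int_{A_{W_\omega}}\Lambda_r(\pi_{W_\omega}(x),W_\omega)\di\nu(x)\Bigr|\le C\eta\bigl(\eps_*+|\Pi-W_\omega|\bigr).
\]
By Theorem~\ref{thm:dec}(i) and \eqref{eq:disint}, the integral has expectation $V(\pi/6)\bar\Lambda_r$. Proposition~\ref{prop:flux} and \eqref{eq:par} then yield
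\[
\EE\Lambda_r(p,\Pi)\ge ct\alpha^2-Ct\alpha\sqrt{\bar\eps}.
\]

\textbf{Step 2.} Let $Q_r$ be the factor multiplying $V(r)$ in \eqref{eq:single}. By Step 1 and Young's inequality,
\[
\EE Q_r\ge1+\frac\kappa4\bar\eps+ct\alpha^2-Ct^2\alpha^2.
\]
We fix $t=t(n,k,r_0)$ so small that Lemma~\ref{lem:variation} applies, that $Q_r\le2$, and that the last term is absorbed. Then $\EE Q_r\ge1+c(\bar\eps+\alpha^2)$ for all $r\in(0,r_0]$.

For a closed set $S\subset F$, a change of variables, the identity $\EE\nu=\sigma$ and \eqref{eq:single} give
\[
\sigma(S+r)=\EE\int_{\Phi^{-1}(S+r)}J\Phi\di\nu\ge V(r)\,\EE\bigl[Q_r\mathbf 1_{\{Z\in S\}}\bigr]\ge V(r)\bigl(1+c(\bar\eps+\alpha^2)-2\mu(F\setminus S)\bigr).
\]
This proves \eqref{eq:local}. Taking $S=F$, we see that \eqref{eq:main} follows if its two integrals are bounded by $C(\bar\eps+\alpha^2)$.

\textbf{Step 3.} Let $W$ be any one of the subspaces $W_\omega$, and let $E:=\Sp^n\cap W^\perp$. By \eqref{eq:broken}, \eqref{eq:par} and \eqref{eq:TV},
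\[
\EE|\Pi-W|^2\le C(\bar\eps+\alpha^2),\qquad\EE\,\dist^2(Z,p)\le C(\bar\eps+\alpha^2).
\]
Since $\dist(p,E)\le C|Wp|\le C|\Pi-W|$, we obtain $\int\dist^2(\cdot,E)\di\mu\le C(\bar\eps+\alpha^2)$. Finally, $\pi_W$ sends $\sigma_{A_W}$ to the uniform measure on $E$. Hence, by \eqref{eq:foot},
\[
V(\pi/6)\fint_E\dist^2(\cdot,F)\di\haus^m\le\EE\int_{A_W}\dist^2(\pi_W(x),Z)\di\nu(x)\le C(\bar\eps+\alpha^2).\qedhere
\]
\end{proof}

\appendix
\section{Appendix}\label{sec:app}

We prove here the version of Gromov's Borsuk--Ulam theorem used in Section~\ref{sec:dec}. The computation is that of \cite{Gromov03} and \cite[Section 2]{Memarian}, with a tower of sphere bundles in place of a product of spheres.

\begin{proposition}\label{prop:BU}
Let $J>m+1$, and let $L_j:\R^{n+1}\to\R^{m-1}$ be linear maps for $m<j<J$. Let $h_v:\mathcal P_J\to\R^k$, indexed by the nodes of depth $J$, be continuous functions which flips relabel in the same way as the cells $K_v$. Then there is a point of $\mathcal P_J$ at which all $h_v$ are equal and $L_ju_v=0$ for every node $v$ of depth $j$, $m<j<J$.
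\end{proposition}

\begin{proof}
For $0\le j\le J$, let $\mathcal P_j$ be the space of admissible choices of the vectors of depth less than $j$. Given these, each vector of depth $j$ ranges over the unit sphere of a subspace which depends continuously on them. This sphere has dimension $d_j=n-j\ge k$ if $j\le m$, and $d_j=n-1=k+m-1$ if $j>m$. Hence $\mathcal P_{j+1}\to\mathcal P_j$ is a bundle with fibre $(\Sp^{d_j})^{2^j}$.

The group generated by the flips acts freely on $\mathcal P_j$, since a nontrivial element reverses the vector at a node of least depth where it acts nontrivially. The quotients $\mathcal Q_j$ are closed topological manifolds, and $\mathcal Q_{j+1}\to\mathcal Q_j$ is a bundle with fibre $(\R\mathrm P^{d_j})^{2^j}$.

For a node $v$ of depth $j<J$, define $h_v$ as the sum of the given functions over the descendants of $v$ of depth $J$. Set
\[
s_v:=(h_{v+}-h_{v-},\,L_ju_v)\in\R^k\times\R^{d_j-k},
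\]
with $L_j:=0$ for $j\le m$. The flip at $v$ changes the sign of $s_v$, permutes the components below $v$, and leaves the others unchanged. Let $\xi_j$ be the vector bundle over $\mathcal Q_j$ associated with this linear action on the components of depth less than $j$. Its rank equals $\dim\mathcal Q_j$, and $(s_v)$ is a section of $\xi_J$.

The bundle $\xi_{j+1}$ is the sum of the pull-back of $\xi_j$ and of a bundle $\xi'$. The restriction of $\xi'$ to a fibre $(\R\mathrm P^{d_j})^{2^j}$ is the sum of $d_j$ copies of the tautological line bundle of each factor, so its top Stiefel--Whitney class is nonzero. Integrating along the fibres modulo $2$, we get
\[
\la w_{\rm top}(\xi_{j+1}),[\mathcal Q_{j+1}]\ra=\la w_{\rm top}(\xi_j),[\mathcal Q_j]\ra=\dots=1.
\]
Therefore the section has a zero. At such a point $L_ju_v=0$ and $h_{v+}=h_{v-}$ for all $v$. By induction from the leaves, the $h_v$ of depth $J$ are all equal.
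\end{proof}

\begin{thebibliography}{CMM19}

\bibitem[AK17]{AK17}
\textsc{A. Akopyan, R. Karasev:} \textit{A tight estimate for the waist of the ball.} Bull. Lond. Math. Soc., {\bf 49} (2017), 690--693.

\bibitem[AK20]{AK20}
\textsc{A. Akopyan, R. Karasev:} \textit{Gromov's waist of non-radial Gaussian measures and radial non-Gaussian measures.} Geometric Aspects of Functional Analysis, Lecture Notes in Math., {\bf 2256}, Springer, 2020. arXiv:1808.07350.

\bibitem[A65]{Almgren}
\textsc{F. J. Almgren:} \textit{The theory of varifolds.} Mimeographed notes, Princeton, 1965.

\bibitem[BBJ17]{BBJ}
\textsc{M. Barchiesi, A. Brancolini, V. Julin:} \textit{Sharp dimension free quantitative estimates for the Gaussian isoperimetric inequality.} Ann. Probab., {\bf 45} (2017), 668--697.

\bibitem[BJ17]{BJ}
\textsc{M. Barchiesi, V. Julin:} \textit{Robustness of the Gaussian concentration inequality and the Brunn--Minkowski inequality.} Calc. Var. Partial Differential Equations, {\bf 56} (2017). arXiv:1608.07990.

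\bibitem[BDF17]{BDF}
\textsc{V. B\"ogelein, F. Duzaar, N. Fusco:} \textit{A quantitative isoperimetric inequality on the sphere.} Adv. Calc. Var., {\bf 10} (2017), 223--265.

\bibitem[B74]{Borell74}
\textsc{C. Borell:} \textit{Convex measures on locally convex spaces.} Ark. Mat., {\bf 12} (1974), 239--252.

\bibitem[B75]{Borell75}
\textsc{C. Borell:} \textit{Convex set functions in $d$-space.} Period. Math. Hungar., {\bf 6} (1975), 111--136.

\bibitem[CMM19]{CMM}
\textsc{F. Cavalletti, F. Maggi, A. Mondino:} \textit{Quantitative isoperimetry \`a la Levy--Gromov.} Comm. Pure Appl. Math., {\bf 72} (2019), 1631--1677.

\bibitem[F69]{Federer}
\textsc{H. Federer:} \textit{Geometric measure theory.} Springer, 1969.

\bibitem[FMP08]{FMP}
\textsc{N. Fusco, F. Maggi, A. Pratelli:} \textit{The sharp quantitative isoperimetric inequality.} Ann. of Math., {\bf 168} (2008), 941--980.

\bibitem[G83]{Gromov83}
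\textsc{M. Gromov:} \textit{Filling Riemannian manifolds.} J. Differential Geom., {\bf 18} (1983), 1--147.

\bibitem[G03]{Gromov03}
\textsc{M. Gromov:} \textit{Isoperimetry of waists and concentration of maps.} Geom. Funct. Anal., {\bf 13} (2003), 178--215.

\bibitem[GM87]{GM}
\textsc{M. Gromov, V. D. Milman:} \textit{Generalization of the spherical isoperimetric inequality to uniformly convex Banach spaces.} Compositio Math., {\bf 62} (1987), 263--282.

\bibitem[Gu14]{Guth}
\textsc{L. Guth:} \textit{The waist inequality in Gromov's work.} The Abel Prize 2008--2012, Springer, 2014.

\bibitem[K17]{Klartag}
\textsc{B. Klartag:} \textit{Convex geometry and waist inequalities.} Geom. Funct. Anal., {\bf 27} (2017), 130--164.

\bibitem[M11]{Memarian}
\textsc{Y. Memarian:} \textit{On Gromov's waist of the sphere theorem.} J. Topol. Anal., {\bf 3} (2011), 7--36.

\bibitem[Pi81]{Pitts}
\textsc{J. T. Pitts:} \textit{Existence and regularity of minimal surfaces on Riemannian manifolds.} Princeton University Press, 1981.

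\bibitem[Pr73]{Prekopa}
\textsc{A. Pr\'ekopa:} \textit{On logarithmic concave measures and functions.} Acta Sci. Math. (Szeged), {\bf 34} (1973), 335--343.

\end{thebibliography}
\end{document}
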